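\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Non-vanishing of quadratic twists along quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the central $L$-values of the quadratic twists of a newform by the integers $n^2+1$. Unless the root number forces all of them to vanish, we show that $\gg X^{1/6-\epsilon}$ distinct twists with $n\le X$ have non-zero central value. We prove the same for a large class of polynomials $An^2+C$. For an arbitrary separable quadratic polynomial, we show that this bound follows from a single non-zero value.
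\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight $2k$ and level $N$ with trivial character. For $d\in\QQ^*$, let $f_d$ be the newform attached to the twist of $f$ by the character $\chi_d$ of $\QQ(\sqrt d)$, and let $w(f_d)$ be its root number. For a polynomial $P$ with integer coefficients, put
$$
\cN_{f,P}(X)=\#\left\{d \;:\;
\begin{array}{l}
d\text{ is the square-free part of some }P(n)\ne0,\\
n\in\ZZ,\ |n|\le X,\text{ and }L(\tfrac12,f_d)\neq0
\end{array}\right\}.
$$
If $f$ corresponds to the elliptic curve $y^2=g(x)$, then $\cN_{f,P}$ counts non-isomorphic fibres of analytic rank zero on the surface $P(n)y^2=g(x)$.

For separable $P$ of positive degree, one expects $\cN_{f,P}(X)\gg X$ whenever the root numbers permit it. For linear $P$ much is known, by Waldspurger \cite{W91}, Friedberg and Hoffstein \cite{FH}, Ono and Skinner \cite{OS} and many others. For elliptic curves, a proof of Goldfeld's conjecture has recently been announced, building on work of Smith \cite{Sm,OA,BT}. Such density theorems say nothing about $n^2+1$, since the square-free parts of these numbers form a set of density zero.

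The analytic study of the surface $(t^2+1)y^2=g(x)$ was taken up by Munshi \cite{M1,M2}, who found infinitely many fibres of rank one in the CM case. This was extended beyond the CM case by Huang and Wei \cite{HW}, Hamdar and Sabuncu \cite{HS}, and Wei and Zhai \cite{WZ}. In these works $t$ is rational, so that there are $Y^{1-o(1)}$ twisting parameters up to $Y$, and the first moment is already at the limit of present methods. For integer $t$ there are only about $Y^{1/2}$ parameters. As far as we know, no bound $\cN_{f,P}(X)\gg X^{\delta}$ was available for general $f$ and any separable quadratic $P$.

We prove such a bound without computing a moment. First we find one non-vanishing twist in the sequence, using a congruence modulo $2$ and a Pell equation. Then we show that this single term is incompatible with the continuous spectrum alone. It forces a Maass form to appear in the spectral expansion of the sequence, and that Maass form produces many more non-zero terms.

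\subsection*{Notations}
We write $e(z)=e^{2\pi iz}$, and $(\cdot,\cdot)_v$ for the Hilbert symbol at a place $v$ of $\QQ$. Square-free integers may be negative. All $L$-functions are normalized to have centre $\frac12$.

Implied constants may depend on $\epsilon>0$ and on the fixed forms, polynomials and residue classes. Lower bounds in $X$ are asserted for all sufficiently large $X$.

We denote by $\cS$ the space of cusp forms of weight $k+\frac12$, with the theta multiplier on some congruence subgroup, which are orthogonal to all unary theta series. The last condition matters only for $k=1$. The space $\cS$ is stable under the slash action of $\mathrm{GL}_2^+(\QQ)$. For $h=\sum c(m)e(mz)\in\cS$ we put $c(m)=0$ when $m\le0$.

\section{Main results}

Our first result concerns $n^2+1$.

\begin{theorem}\label{thm-basic}
Let $P(n)=n^2+1$, and suppose that $w(f_{P(n)})=1$ for some $n\in\ZZ$. Then
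$$
\cN_{f,P}(X)\gg X^{\frac16-\epsilon}.
$$
\end{theorem}

The hypothesis is necessary, since otherwise $\cN_{f,P}(X)=0$. For elliptic curves we obtain the following.

\begin{corollary}\label{cor-ell}
Let $E/\QQ$ be an elliptic curve which has root number $1$ or has a prime of multiplicative reduction. Among the twists of $E$ by $n^2+1$, $1\le n\le X$, there are $\gg X^{1/6-\epsilon}$ non-isomorphic curves of rank zero.
\end{corollary}

Theorem \ref{thm-basic} is one case of a more general statement.

\begin{theorem}\label{thm-diag}
Let $P(n)=An^2+C$, with $A$ square-free, $C\ne0$ and $\gcd(C,N)=1$. Assume that $-AC$ either is a square or is not a sum of two squares. If $w(f_{P(n)})=1$ for some $n\in\ZZ$ with $AP(n)>0$, then
$$
\cN_{f,P}(X)\gg X^{\frac16-\epsilon}.
$$
\end{theorem}

The assumption on $-AC$ always holds when $AC>0$. The theorem also applies to $n^2-1$. Thus, if $w(f_d)=1$ for some $d>0$, then $L(\frac12,f_d)\ne0$ for $\gg X^{1/6-\epsilon}$ real quadratic fields $\QQ(\sqrt d)$ with fundamental unit at most $X$.

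For an arbitrary quadratic polynomial we have:

\begin{theorem}\label{thm-one}
Let $P$ be a quadratic polynomial with integer coefficients, leading coefficient $A$ and non-zero discriminant. If $L(\frac12,f_{P(n_0)})\neq0$ for one $n_0\in\ZZ$ with $AP(n_0)>0$, then
$$
\cN_{f,P}(X)\gg X^{\frac16-\epsilon}.
$$
\end{theorem}

The hypothesis is again necessary, and when it holds it can be confirmed by a finite computation. We do not prove that it follows from the root number condition for every $P$. A result of the same shape, for simultaneous twists of two forms by all discriminants, is due to Munshi \cite{M3}.

The analytic core of these theorems is a lower bound for Fourier coefficients.

\begin{theorem}\label{thm-omega}
Let $h=\sum_{m\ge1}c(m)e(mz)\in\cS$, let $a\neq0$ be an integer, and let $\cA\subset\ZZ$ be a residue class. If $c(n^2+a)\neq0$ for one $n\in\cA$, then
$$
\sum_{n\in\cA}|c(n^2+a)|\,e^{-n^2/X^2}\gg X^{k}.
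$$
\end{theorem}

Spectral expansions of sums over $n^2+a$ go back to Sarnak \cite{Sa}. They were used in \cite{Bl,TT,KLW} to give upper bounds and asymptotics in integral weight. Theorem \ref{thm-omega} goes in the opposite direction. It fails for unary theta series of weight $\frac32$, because $n^2+a$ is a square only finitely often.

\section{Preliminary lemmas}

\subsection{Central values}

If $\pi$ is the automorphic representation of $f$, then
$$
w(f_d)=\prod_v\varepsilon(\tfrac12,\pi_v\otimes\chi_{d,v})\chi_{d,v}(-1),
$$
and the factors at primes $p\nmid N$ equal $1$. So $w(f_d)$ depends only on the sign of $d$ and on its classes in $\QQ_p^*/\QQ_p^{*2}$ for $p\mid N$.

For a finite set of primes $S$, we write $d\sim_S d'$ if $d/d'$ is positive and is a square in $\QQ_p$ for every $p\in S$.

\begin{lemma}\label{lem-FH}
If $w(f_{d_0})=1$ and $S$ is finite, then $L(\frac12,f_d)\ne0$ for infinitely many square-free $d\sim_Sd_0$.
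\end{lemma}

\begin{proof}
See \cite[Theorem B]{FH}.
\end{proof}

For square-free $d$ we also use the bound
\begin{equation}\label{eq-weyl}
L(\tfrac12,f_d)\ll|d|^{\frac13+\epsilon}.
\end{equation}
In this generality it is due to Nelson \cite[Theorem 1.1]{Ne}, following \cite{CI,PY}. An exponent $\vartheta$ in place of $\frac13$ gives the exponent $\frac12-\vartheta$ in place of $\frac16$ in our theorems. For example, the earlier bound $\vartheta=\frac38$ of Blomer and Harcos \cite{BH} gives $\frac18$.

\subsection{Forms of half-integral weight}

\begin{lemma}\label{lem-wald}
Let $m_0>0$ be square-free and coprime to $2N$, with $L(\frac12,f_{m_0})\neq0$. There is a form $h=\sum c(m)e(mz)\in\cS$ on some $\Gamma_0(M)$, with a character, such that $M$ has the same prime factors as $2N$, $c(m_0)\ne0$, and
\begin{equation}\label{eq-wald}
|c(m)|^2\ll m^{k-\frac12+\epsilon}\,|L(\tfrac12,f_m)|\qquad(m\ge1,\ \gcd(m,M)=1).
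\end{equation}
\end{lemma}

\begin{proof}
This is a classical form of Waldspurger's theorems, and we recall how to extract it. Let $\psi$ be the additive character of $\mathbb A/\QQ$ with $\psi_\infty(x)=e(x)$, and put $\psi^m(x)=\psi(mx)$. By \cite{W80,W91}, the theta lift of $\pi\otimes\chi_{m_0}$ with respect to $\psi^{m_0}$ is an irreducible cuspidal representation $\tilde\pi$ of the metaplectic group, with the following properties. It is orthogonal to the unary theta series, holomorphic of lowest weight $k+\frac12$, and unramified outside $2N$. Its $\psi^{m_0}$-Whittaker functional is non-zero. If its $\psi^m$-Whittaker functional is non-zero, then $L(\frac12,f_m)\neq0$.

Take the lowest weight vector at infinity and the spherical vector at $p\nmid2N$. The local $\psi^{m_0}$-functional is non-zero on the spherical vector, since $m_0$ is square-free. At $p\mid2N$ take any vector on which this functional is non-zero, and average it over the upper unipotent matrices of $\mathrm{SL}_2(\ZZ_p)$. This gives a form on some $\Gamma_1(M)$ with $c(m_0)\neq0$. Let $h$ be one of its components under the diamond operators which has $c(m_0)\ne0$. It is an eigenform of $T_{p^2}$ for $p\nmid M$.

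Let $m,m'$ be square-free and coprime to $M$, with $m/m'$ a square in $\QQ_p$ for all $p\mid M$. Then \cite[Corollaire 2]{W81} gives
$$
|c(m)|^2\,m'^{\,k-\frac12}\,|L(\tfrac12,f_{m'})|=|c(m')|^2\,m^{k-\frac12}\,|L(\tfrac12,f_{m})|.
$$
There are finitely many local classes, so \eqref{eq-wald} holds for square-free $m$. The Hecke relations \cite{Sh} and Deligne's bound give $c(mr^2)\ll|c(m)|r^{k-1/2+\epsilon}$ for $\gcd(r,M)=1$, which proves the general case.
\end{proof}

In the next lemma, the passage to integral weight modulo $2$ is due to Ono and Skinner \cite{OS}. Trace identities were applied to coefficients at primes by Bella\"iche \cite{Be}, and a related calculation modulo $2$ appears in \cite[Appendix B]{Lac}.

\begin{lemma}\label{lem-mod2}
Let $h=\sum c(m)e(mz)$ be a non-zero modular form of weight $k+\frac12$ on $\Gamma_0(M)$, $4\mid M$, with a character. Suppose that $c(m)=0$ whenever $m$ is a square or $\gcd(m,M)>1$. Then $c(q)\ne0$ for infinitely many primes $q$.
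\end{lemma}

\begin{proof}
The space containing $h$ has a basis with coefficients in a number field and bounded denominators \cite[Lemma 8]{SS}. Write $h$ as a combination of forms with algebraic coefficients, using scalars that are linearly independent over $\overline\QQ$. Each of these forms is supported inside the support of $h$, so we may replace $h$ by one of them. Embed $\overline\QQ$ in $\overline\QQ_2$, and scale $h$ so that $\max|c(m)|_2=1$.

The form $h(z)\sum_{n\in\ZZ}e(n^2z)=\sum c'(m)e(mz)$ has weight $k+1$ and some character $\chi$, and $|c'(m)-c(m)|_2\le\frac12$. Decomposing it into eigenforms of the Hecke operators prime to $M$, we get
$$
c'(m)=\sum_i\alpha_i\lambda_i(m)\qquad(\gcd(m,M)=1).
$$
For $p\nmid M$ we have $\lambda_i(p)=\operatorname{tr}\rho_i(\mathrm{Frob}_p)$, where the $\rho_i$ are continuous two-dimensional $2$-adic Galois representations. They have a common determinant $\delta$, given by $\delta(\mathrm{Frob}_p)=\chi(p)p^k$.

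Let $\mathcal O$ be the valuation ring of $\overline\QQ_2$. Let $\mathcal T$ be the $\mathcal O$-span of the vectors $T(\sigma)=(\operatorname{tr}\rho_i(\sigma))_i$, for $\sigma\in\mathrm{Gal}(\overline\QQ/\QQ)$. It is closed under componentwise multiplication, because
$$
T(\sigma)T(\tau)=T(\sigma\tau)+\delta(\tau)T(\sigma\tau^{-1}).
$$
Let $m$ be a non-square coprime to $M$. The Hecke recursion expresses $(\lambda_i(m))_i$ as a polynomial over $\mathcal O$ in the $T(\mathrm{Frob}_p)$, $p\mid m$. This polynomial has no constant term, since some prime divides $m$ to an odd power. Hence $(\lambda_i(m))_i\in\mathcal T$.

Suppose that $c(q)=0$ for all large primes $q$. Then $|c'(q)|_2\le\frac12$ for these $q$. By Chebotarev's theorem and continuity, $|\sum\alpha_ix_i|_2\le\frac12$ for every $(x_i)\in\mathcal T$. It follows that $|c(m)|_2\le\frac12$ for all $m$, a contradiction.
\end{proof}

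\begin{lemma}\label{lem-prime}
Let $S$ be a finite set of primes containing those dividing $2N$, and let $q_0\notin S$ be a prime with $w(f_{q_0})=1$. Then $L(\frac12,f_q)\neq0$ for infinitely many primes $q\sim_Sq_0$.
\end{lemma}

\begin{proof}
Enlarge $S$ by an odd prime modulo which $q_0$ is a non-residue. By Lemma \ref{lem-FH} there is a square-free $m_0\sim_Sq_0$ with $L(\frac12,f_{m_0})\ne0$. Take $h$ from Lemma \ref{lem-wald}, and keep only the terms for which $m\sim_Sq_0$ and $m$ has no prime factor in $S$.

The resulting series is non-zero and is a linear combination of quadratic twists of $h$. So it is a modular form with the same character, of a level whose prime factors are the primes in $S$. Its coefficients at squares vanish. Now apply Lemma \ref{lem-mod2} and \eqref{eq-wald}.
\end{proof}

\subsection{Pell equations}

We need a family of integers $d$, with one prime factor left free, for which $\mu x^2+1=dy^2$ is solvable. We construct it using R\'edei's matrix \cite{Re}.

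\begin{lemma}\label{lem-pell}
Let $\mu$ be a square-free integer which is positive or has a prime factor $\equiv3\pmod4$. Let $\xi=\mu n_0^2+1$, where $n_0\in\ZZ$ and $\mu\xi>0$. Let $S$ be a finite set of primes containing those dividing $2\mu$.

Then there is a square-free integer $d_1q_0\sim_S\xi$, with $q_0\notin S$ prime, that has the following property. If $S'=S\cup\{p:p\mid d_1\}$, then for every prime $q\sim_{S'}q_0$ the equation
$$
\mu x^2+1=d_1q\,y^2
$$
has a solution in integers.
\end{lemma}

\begin{proof}
Let $d_S$ be the sign of $\xi$ times the product of the primes of $S$ dividing $\xi$ to an odd power. For distinct primes $q_1,\dots,q_s\notin S$, $s\ge1$, put $d=d_Sq_1\cdots q_s$. Call the tuple admissible if:
\begin{itemize}
\item[(a)] $\leg{-\mu}{q_i}=1$ for all $i$;
\item[(b)] $d\sim_S\xi$;
\item[(c)] among the square-free integers with all prime factors in $S$, only $1$ and $-\mu$ are squares modulo every $q_i$.
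\end{itemize}
These conditions depend only on the residues of the $q_i$ modulo $8\prod_{p\in S}p$.

Admissible tuples exist. By Dirichlet's theorem we can choose $q_1,\dots,q_{s-1}$ to satisfy (a) and (c), and then $q_s$ to satisfy (b). Since $\xi$ is a norm from $\QQ(\sqrt{-\mu})$, we have $(-\mu,d)_v=1$ for every $v\neq q_s$. The product formula then gives (a) for $q_s$.

For an admissible tuple, $D=\mu d>1$ is square-free, because $\xi\equiv1\pmod\mu$. Also
\begin{equation}\label{eq-hilb}
(d,D)_v=(-\mu,D)_v=(-\mu,d)_v=1\quad\text{for all }v.
\end{equation}
Let $R$ be the set of primes ramified in $\QQ(\sqrt D)$. Define an $R\times R$ matrix $H$ over $\mathbb F_2$ by $(-1)^{H_{p,\ell}}=(p,D)_\ell$. For $p\in R$ and $v\notin R$ we have $(p,D)_v=1$, so each row of $H$ sums to zero.

The left kernel of $H$ corresponds to the positive square-free products $\nu$ of primes in $R$ with $(\nu,D)_v=1$ for all $v$. Let $\nu_0>1$ be whichever of $d,-\mu$ is positive. By \eqref{eq-hilb} it lies in the left kernel.

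\medskip
\emph{Step 1: some admissible tuple makes $H$ of corank one.}
Fix $s$ and the residues of the $q_i$, and choose the tuple so that $H$ has maximal rank.

Let $i\ne j$. By Dirichlet's theorem and quadratic reciprocity, we can choose the primes again, with the same residues, so that $\leg{q_i}{q_j}$ and $\leg{q_j}{q_i}$ change sign and all other mutual Legendre symbols are unchanged. Since the row sums remain zero, this replaces $H$ by $H+\mathbf e\mathbf e^T$, where $\mathbf e$ is the indicator vector of $\{q_i,q_j\}$.

Suppose that $\mathbf u^TH=0$, $H\mathbf w=0$ and $\mathbf u\cdot\mathbf e=\mathbf w\cdot\mathbf e=1$. Multiplying by $\mathbf u^T$ shows that $\ker(H+\mathbf e\mathbf e^T)\subset\ker H\cap\mathbf e^\perp$, a proper subspace of $\ker H$. This contradicts maximality.

Two non-constant $\mathbb F_2$-valued functions on a set always separate a common pair of points. Hence either every vector in the left kernel is constant on $\{q_1,\dots,q_s\}$, or every vector in the right kernel is.

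In the first case, let $\nu$ be in the left kernel. One of $\nu,d\nu$ has square-free part $\nu'$ with all prime factors in $S$. By \eqref{eq-hilb}, $\leg{\nu'}{q_i}=(\nu',D)_{q_i}=1$ for all $i$. So $\nu'\in\{1,-\mu\}$ by (c), and $\nu\in\{1,-\mu,d,-D\}$. As $\nu>0$, we get $\nu\in\{1,\nu_0\}$.

In the second case, consider a vector in the right kernel. After adding the all-ones vector if necessary, it is the indicator of a set $I\subset R\cap S$. We must show that $I$ is empty.

Write the discriminant of $\QQ(\sqrt D)$ as a product $\prod_{\ell\in R}\ell^*$ of prime discriminants, and put $D_I=\prod_{\ell\in I}\ell^*$. The row of a prime $p\in R\setminus I$ says that $\leg{D_I}{p}=1$. Taking $p=q_1,\dots,q_s$ and using (c), we see that if $I$ is non-empty, then $D_I$ equals $-\mu$ up to a square. Summing the rows of the primes dividing $D$ gives
$$
1=\prod_{\ell\in I}(D,D)_\ell=\prod_{\ell\in I}(-1,D)_\ell=\operatorname{sgn}D_I.
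$$
So $\mu<0$, and $\mu$ has a prime factor $p\equiv3\pmod 4$, which lies in $I$. The indicator of $R\setminus I$ is also in the right kernel, and $D_{R\setminus I}$ equals $-d$ up to a square. The row of $p$ therefore gives $\leg{-d}{p}=1$. But $\leg dp=\leg\xi p=1$, a contradiction.

\medskip
\emph{Step 2: if $H$ has corank one, then $\mu x^2+1=dy^2$ is solvable.}
Let $\varepsilon>1$ be the least unit of norm $1$ in $\QQ(\sqrt D)$. Divide $1+\varepsilon$ by its largest rational integer factor to obtain $\alpha>0$. Then $\alpha/\bar\alpha=\varepsilon$, so $(\alpha)$ is a product of distinct ramified prime ideals. The norm of $\alpha$ is positive and lies in the left kernel. It is not $1$, since otherwise $\alpha^2=\varepsilon$, contradicting minimality. So it is $\nu_0$.

Write $D=\nu_0\nu_1$. If $\alpha\in\ZZ[\sqrt D]$, dividing the norm equation by $\nu_0$ gives integers with
\begin{equation}\label{eq-pell}
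\nu_0U^2-\nu_1V^2=1.
\end{equation}
Otherwise $D$ is odd, and we get $\nu_0U^2-\nu_1V^2=4$ with $U,V$ odd. In that case
$$
\left(\frac{U\sqrt{\nu_0}+V\sqrt{\nu_1}}2\right)^3=\frac{U(1+\nu_1V^2)}2\sqrt{\nu_0}+\frac{V(3+\nu_1V^2)}2\sqrt{\nu_1}
$$
provides an integer solution of \eqref{eq-pell}. Since $(\nu_0,\nu_1)$ is $(d,\mu)$ or $(-\mu,-d)$, this is the required equation.

\medskip
Finally, take a tuple from Step 1, and put $q_0=q_s$ and $d_1=d/q_s$. Replacing $q_s$ by a prime $q\sim_{S'}q_0$ preserves both admissibility and the matrix $H$. So Step 2 applies to $d_1q$.
\end{proof}

\subsection{Whittaker functions}

Fix $\kappa\in\{\frac k2,-\frac k2\}$ and put $b=\frac{k+3}2-\kappa$, so that $b\ge\frac32$. Define
$$
V_t(Y)=Y^{-\frac12}e^{\frac Y2}W_{\kappa,it}(Y),\qquad
\gamma(t)=\frac{\Gamma(-2it)}{\Gamma(\frac12-\kappa-it)}.
$$
For real $t\neq0$ we have $\gamma(t)\ne0$. For real $t$ with $|t|\ge\frac14$, Stirling's formula gives $\gamma(t)\ll|t|^ke^{-\pi|t|/2}$.

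\begin{lemma}\label{lem-small}
For real $t\ne0$ and $0<Y\le1$,
$$
V_t(Y)=\gamma(t)Y^{it}+\gamma(-t)Y^{-it}+O\left(Y^{\frac34}(1+|t|)^ke^{-\pi|t|/2}\right).
$$
\end{lemma}

\begin{proof}
By \cite[(13.14.33)]{DLMF},
$$
V_t(Y)=\sum_\pm\gamma(\pm t)Y^{\pm it}\,{}_1F_1(\tfrac12-\kappa\pm it;1\pm2it;Y).
$$
The power series shows that each ${}_1F_1$ is $1+O(Y)$, uniformly for $|\Im t|\le\frac14$. This proves the claim for $|t|\ge\frac14$. In the disc $|t|\le\frac14$ the error is an even function of $t$ with at most a simple pole at $0$, so it is holomorphic. It is $O(Y^{3/4})$ on the boundary, and hence also inside.
\end{proof}

By \cite[(13.16.9)]{DLMF} we have
\begin{equation}\label{eq-laplace}
Y^{-\frac k2-1}V_t(Y)=\int_0^\infty e^{-uY}K_t(u)\,du,
\end{equation}
where
$$
K_t(u)=\frac{u^{b-1}}{\Gamma(b)}\,{}_2F_1(\tfrac12-\kappa+it,\tfrac12-\kappa-it;b;-u).
$$
For every complex $t$, the function $K_t$ is continuous on $[0,\infty)$, has polynomial growth, and vanishes at $0$.

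\begin{lemma}\label{lem-K}
For real $t$ and $u\ge0$ we have $K_t(u)\ll(1+|t|)^{\frac12-b}(1+u)^{O(1)}$.
\end{lemma}

\begin{proof}
Put $T=1+|t|$, $u=\sinh^2v$, $\alpha=b-1$ and $\beta=1-2\kappa-b$. Let $\varphi(v)$ be the hypergeometric function above, and put
$$
\psi(v)=(\sinh v)^{\alpha+\frac12}(\cosh v)^{\beta+\frac12}\varphi(v).
$$
Then $\psi$ is real, and the hypergeometric equation becomes
$$
\psi''+\left(4t^2-\frac{\alpha^2-\frac14}{\sinh^2v}+\frac{\beta^2-\frac14}{\cosh^2v}\right)\psi=0.
$$

Let $v_0=1/(2T)$. For $v\le v_0$ we have $T\sinh v\le\sinh\frac12<1$, and the $j$-th term of the series for $\varphi$ is $\ll(j+1)^{k}(T\sinh v)^{2j}$. So $\varphi\ll1$ and $\varphi'\ll T$ in this range. It follows that $\psi\ll T^{1/2-b}$ and $\psi'\ll T^{3/2-b}$ there.

For $v\ge v_0$, the function $\mathcal E=\psi'^2+4T^2\psi^2$ satisfies
$$
|\mathcal E'|\ll\left(1+\frac1{Tv^2}\right)\mathcal E.
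$$
Integrating gives $\mathcal E(v)\ll e^{O(v)}\mathcal E(v_0)$. Thus $\psi(v)\ll T^{1/2-b}e^{O(v)}$ for all $v\ge0$. The lemma follows, since $b\ge\frac32$ and
\[
\Gamma(b)K_t(u)=(\sinh v)^{b-\frac32}(\cosh v)^{-\beta-\frac12}\psi(v).\qedhere
\]
\end{proof}

\subsection{The spectral expansion}

\begin{lemma}\label{lem-shimura}
Let $\sum_{m\in\QQ}c(m)e(mz)\in\cS$, let $r\in\QQ_{>0}$, and let $\phi$ be a periodic function on $\ZZ$. The series
$$
Z(s)=\sum_{n\ge1}\phi(n)c(rn^2)n^{-2s-k+1}
$$
continues meromorphically, and $\int_{-T}^T|Z(\frac12+it)|\,dt\ll T^{1+\epsilon}$ for $T\ge1$.
\end{lemma}

\begin{proof}
On the positive integers, $\phi$ is a linear combination of functions supported on the multiples of some $\ell$ and equal there to $\psi(n/\ell)$, with $\psi$ a Dirichlet character. Replacing $r$ by $r\ell^2$, we may assume that $\phi=\psi$.

The series $\sum_{m\in\ZZ}c(rm)e(mz)$ lies in $\cS$ and has period $1$. So it is a sum of forms in $\cS$ on some $\Gamma_0(M)$ with characters. We may therefore assume that $r=1$ and that the form has a character.

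The Shimura lift of such a form is a cusp form of weight $2k$ \cite{Sh,Ci}. For $k=1$ this uses the orthogonality to unary theta series. Twisting the lift by $\psi$, we obtain
$$
Z(s)=\frac{L(2s-\frac12,g)}{L(2s,\psi')}
$$
for a cusp form $g$ of weight $2k$ and a Dirichlet character $\psi'$. Now use Cauchy--Schwarz and the classical bounds
\[
\frac1{L(1+it,\psi')}\ll(1+|t|)^\epsilon,\qquad\int_{-T}^T|L(\tfrac12+it,g)|^2dt\ll T^{1+\epsilon}.\qedhere
\]
\end{proof}

Let $h,a,\cA$ be as in Theorem \ref{thm-omega}, and take $\kappa=\operatorname{sgn}(a)\,k/2$. For $Y>0$ put
$$
\Phi(Y)=\sum_{n\in\cA}c(n^2+a)e^{-u_nY},\qquad u_n=\frac{\min(n^2,n^2+a)}{|a|}.
$$
Note that $u_n\ge0$ in every non-zero term.

\begin{lemma}\label{lem-spectral}
There is an expansion
\begin{equation}\label{eq-spectral}
Y^{\frac k2}\Phi(Y)=\sum_j\omega_jV_{t_j}(Y)+\int_\RR\omega(t)V_t(Y)\,dt.
\end{equation}
Here the $t_j$ are distinct. Finitely many lie in $i\RR$, and the others are positive and have no finite limit point. Moreover,
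\begin{equation}\label{eq-weights}
\sum_j|\omega_j|(1+|t_j|)^ke^{-\pi|t_j|/2}<\infty,\qquad
\int_\RR|\omega(t)|(1+|t|)^{\frac12-b}dt<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta(z)=\sum_{n\in\cA}e(n^2z)$, a modular form of weight $\frac12$. For a suitable $Q$ divisible by $8$, the function
$$
F(z)=y^{\frac{k+1}2}h(z)\overline{\theta(z)},\qquad y=\Im z,
$$
transforms under $\Gamma_1(Q)$ with the unitary automorphy factor of weight $k$. It decays rapidly at all cusps, and so do its images under powers of the weight $k$ Laplacian. With $Y=4\pi|a|y$, its $a$-th Fourier coefficient is $y^{(k+1)/2}e^{-Y/2}\Phi(Y)$.

Expand $F$ in an orthonormal basis of the discrete spectrum and in the Eisenstein series $E_{\mathfrak a}(z,\frac12+it)$, as in \cite[\S4]{DFI}. An eigenfunction with eigenvalue $\frac14+t^2$ has $a$-th Fourier coefficient $\rho\,W_{\kappa,it}(Y)$ for some constant $\rho$. Taking $a$-th coefficients and collecting equal eigenvalues gives \eqref{eq-spectral}.

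In the discrete spectrum, the standard mean square bounds for Fourier coefficients give $\rho\ll(1+|t_j|)^{O(1)}e^{\pi|t_j|/2}$. The inner products with $F$ decay faster than any power of $t_j$, by self-adjointness of the Laplacian. With Weyl's law, this proves the first bound in \eqref{eq-weights}.

Up to a constant factor, $\omega(t)=\sum_{\mathfrak a}\langle F,E_{\mathfrak a}(\cdot,\frac12+it)\rangle\rho_{\mathfrak a}(t)$. By the explicit Fourier expansion of Eisenstein series \cite{Yo}, $\rho_{\mathfrak a}(t)$ is a finite sum of bounded functions divided by $\Gamma(\frac12+\kappa+it)L(1+2it,\psi)$, for various Dirichlet characters $\psi$. Hence
$$
\rho_{\mathfrak a}(t)\ll(1+|t|)^{-\kappa+\epsilon}e^{\pi|t|/2}.
$$

At any cusp, $\theta$ has an expansion $\sum_{n\in\ZZ}\phi(n)e(rn^2z)$ with $\phi$ periodic and $r\in\QQ_{>0}$, and $h$ is replaced by another element of $\cS$. Unfolding therefore gives
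$$
\langle F,E_{\mathfrak a}(\cdot,\bar s)\rangle=C_{\mathfrak a}B_{\mathfrak a}^{-s}\,\Gamma\left(s+\tfrac{k-1}2\right)Z_{\mathfrak a}(s),
$$
where $C_{\mathfrak a}$ and $B_{\mathfrak a}>0$ are constants and $Z_{\mathfrak a}$ is a series as in Lemma \ref{lem-shimura}. Since $\frac{k-1}2-\kappa+\frac12-b=-\frac32$, Stirling's formula yields
$$
|\omega(t)|(1+|t|)^{\frac12-b}\ll(1+|t|)^{-\frac32+\epsilon}\sum_{\mathfrak a}|Z_{\mathfrak a}(\tfrac12-it)|.
$$
This is integrable by Lemma \ref{lem-shimura}.
\end{proof}

\section{Proofs of main results}

We start with Theorem \ref{thm-omega}, on which the other results depend.

\begin{proof}[Proof of Theorem \ref{thm-omega}]
We first claim that $\omega_j\ne0$ for some $t_j>0$. Suppose not, so that the sum in \eqref{eq-spectral} is finite. Consider the two functions on $[0,\infty)$ given by
$$
\Sigma_1(u)=\sum_{\substack{n\in\cA\\u_n\le u}}c(n^2+a),\qquad
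\Sigma_2(u)=\sum_j\omega_jK_{t_j}(u)+\int_\RR\omega(t)K_t(u)\,dt.
$$
By Lemma \ref{lem-K}, \eqref{eq-weights} and dominated convergence, $\Sigma_2$ is continuous, has polynomial growth, and vanishes at $0$. By \eqref{eq-laplace}, \eqref{eq-spectral} and Fubini's theorem, its Laplace transform is $\Phi(Y)/Y$.

This is also the Laplace transform of $\Sigma_1$. Both functions are right-continuous, so $\Sigma_1=\Sigma_2$. Thus $\Sigma_1$ is a continuous step function vanishing at $0$, and it is identically zero.

Now take $n\in\cA$ with $|n|$ minimal such that $c(n^2+a)\ne0$. Then $\Sigma_1(u_n)$ equals $c(n^2+a)$ or $2c(n^2+a)$. This contradiction proves the claim. Fix $t_*=t_j>0$ with $\omega_j\neq0$.

Next we isolate the frequency $t_*$. Put $\Psi(v)=e^{-kv/2}\Phi(e^{-v})$. By \eqref{eq-spectral}, \eqref{eq-weights} and Lemma \ref{lem-small}, as $v\to\infty$ we have
$$
\Psi(v)=p(v)+\sum_{t_j>0}\omega_j\sum_\pm\gamma(\pm t_j)e^{\mp it_jv}
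+\int_\RR\omega(t)\sum_\pm\gamma(\pm t)e^{\mp itv}\,dt+o(1).
$$
Here $p(v)$ comes from the finitely many $t_j\in i\RR$. By the expansion of the Whittaker function at its regular singular point $0$, we may take $p$ to be a finite linear combination of functions $e^{\sigma v}$ and $ve^{\sigma v}$ with $\sigma$ real.

The constants and the translates of $p$ span a finite-dimensional space which does not contain $e^{-it_*v}$. So there is $\eta\in C_c^\infty(\RR)$ which integrates to zero against this space, and for which $\hat\eta(t)=\int\eta(w)e^{-itw}dw$ is non-zero at $t_*$.

Since $\hat\eta(0)=0$, the functions $\omega(t)\gamma(\pm t)\hat\eta(\pm t)$ are integrable. The Riemann--Lebesgue lemma gives
$$
\int_\RR\eta(w)\Psi(v+w)\,dw=\sum_{t_j>0}\omega_j\sum_\pm\gamma(\pm t_j)\hat\eta(\pm t_j)e^{\mp it_jv}+o(1).
$$
The series converges absolutely, and its coefficient at $e^{-it_*v}$ is non-zero. It is therefore a non-zero uniformly almost periodic function. So its absolute value exceeds a fixed positive number somewhere in every interval of some fixed length.

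As $\eta$ has compact support, $\Psi$ has the same property for large $v$. In other words, there is $B>1$ such that, for every small $Y$, some $Y'\in[Y,BY]$ satisfies $|\Phi(Y')|\gg Y^{-k/2}$. Hence
$$
\sum_{n\in\cA}|c(n^2+a)|e^{-u_nY}\ge|\Phi(Y')|\gg Y^{-\frac k2}.
$$
Taking $Y=|a|/X^2$ completes the proof.
\end{proof}

We now pass from Fourier coefficients to central values.

\begin{proof}[Proof of Theorem \ref{thm-one}]
Let $\Delta$ be the discriminant of $P$, and put $d_0=P(n_0)$. Apply Lemma \ref{lem-wald} to $f_{d_0}$ with $m_0=1$, obtaining $h$ and $M$. The polynomial
$$
P_1(n)=\frac{P(n_0+d_0Mn)}{d_0}=A_1n^2+B_1n+1
$$
has $A_1=Ad_0M^2>0$ and $B_1=MP'(n_0)$. Its values are coprime to $M$, and
$$
4A_1P_1(n)=(2A_1n+B_1)^2-M^2\Delta.
$$
Since $c(P_1(0))=c(1)\ne0$, Theorem \ref{thm-omega} applies to $h(4A_1z)$ with $a=-M^2\Delta$ and $\cA=B_1+2A_1\ZZ$. It gives
$$
\sum_{n\in\ZZ}|c(P_1(n))|e^{-n^2/X^2}\gg X^k.
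$$

By \eqref{eq-weyl} and \eqref{eq-wald},
$$
c(P_1(n))\ll(1+|n|)^{k-\frac16+\epsilon}.
$$
The terms with $|n|>X\log X$ contribute $O(1)$. So $c(P_1(n))\ne0$ for $\gg X^{1/6-\epsilon}$ integers $|n|\le X\log X$. For each of them, \eqref{eq-wald} shows that $L(\frac12,f_{P(n_0+d_0Mn)})\ne0$. After rescaling $X$, we have $L(\frac12,f_{P(n)})\neq0$ for $\gg X^{1/6-\epsilon}$ integers $|n|\le X$.

It remains to see that each square-free part $d$ occurs for $O(\log X)$ of these $n$, uniformly in $d$. If $P(n)=dy^2$, then $x=P'(n)$ satisfies
$$
x^2-4Ady^2=\Delta.
$$
If $Ad$ is negative or a square, there are $O(1)$ solutions. Otherwise $x+2y\sqrt{Ad}$ generates one of $O(1)$ ideals of norm $|\Delta|$ in $\QQ(\sqrt{Ad})$, and both of its conjugates are $O(X)$. A fundamental unit is at least $\frac{1+\sqrt5}2$, so each ideal has $O(\log X)$ such generators.
\end{proof}

For Theorem \ref{thm-diag} it is now enough to produce one non-vanishing twist. The choice $A=C=1$ gives Theorem \ref{thm-basic}.

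\begin{proof}[Proof of Theorem \ref{thm-diag}]
Let $\mu$ be the square-free part of $AC$. The number $C\mu/A$ is a rational square. Its valuations are at least $-1$, since $A$ is square-free, and they vanish at primes not dividing $C$. So $C\mu/A=r^2$ for an integer $r$ coprime to $N$, and
$$
P(rx)=C(\mu x^2+1).
$$

Take $n$ with $AP(n)>0$ and $w(f_{P(n)})=1$. The root number does not change if $n$ is replaced by a large integer congruent to it modulo a high power of $N$. We may therefore assume that $n=rn_0$. Then $\xi=\mu n_0^2+1$ satisfies $\mu\xi>0$ and $w(f_{C\xi})=1$. Let $S$ be the set of primes dividing $2ACN$.

Suppose first that $\mu=-1$. By Lemma \ref{lem-FH}, applied to $f_C$, there is a square-free $d<-1$ with $L(\frac12,f_{Cd})\neq0$. The Pell equation $1-x^2=dy^2$ has a solution with $y\ne0$.

Suppose now that $\mu\neq-1$. By the assumption on $-AC$, the integer $\mu$ is positive or has a prime factor $\equiv3\pmod4$. Let $d_1,q_0,S'$ be given by Lemma \ref{lem-pell}. Since $d_1q_0\sim_S\xi$, we have $w(f_{Cd_1q_0})=1$. Lemma \ref{lem-prime}, applied to $f_{Cd_1}$ and $S'$, gives a prime $q\sim_{S'}q_0$ such that $d=d_1q$ satisfies $L(\frac12,f_{Cd})\ne0$. By Lemma \ref{lem-pell}, the equation $\mu x^2+1=dy^2$ has a solution, and $y\neq0$ because $\mu\ne-1$.

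In both cases $P(rx)=Cdy^2$ has the sign of $A$, and $L(\frac12,f_{P(rx)})\neq0$. Theorem \ref{thm-one} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ell}]
Let $f$ be the newform attached to $E$. By Kolyvagin's theorem \cite{Ko}, a twist with non-zero central value has rank zero. So we only need to check the hypothesis of Theorem \ref{thm-basic}. If $w(f)=1$, take $n=0$.

Otherwise, let $p$ be a prime of multiplicative reduction. Choose $n$ divisible by $\ell^2$ for all other primes $\ell\mid N$. If $p=2$, require also that $n\equiv2\pmod4$. If $p$ is odd, require that $n^2+1$ be congruent to the least positive non-residue modulo $p$. Then $\chi_{n^2+1}$ is trivial at infinity and at each $\ell$, and it is the non-trivial unramified quadratic character at $p$. Hence $w(f_{n^2+1})=-w(f)=1$.
\end{proof}

\end{document}
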